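\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Local boundary rigidity of surfaces]
{A Holmgren theorem for the geodesic flow\\
and local boundary rigidity of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a smooth Riemannian surface whose boundary is strictly
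convex at a point $p$. We prove that the distances between boundary
points near $p$ determine $g$ near $p$, up to a diffeomorphism fixing
the boundary. This is the two-dimensional case of the local boundary
rigidity problem, which Stefanov, Uhlmann and Vasy solved in higher
dimensions. The proof rests on a uniqueness theorem of Holmgren type
for the geodesic vector field, in which no analyticity is assumed.
Further applications are the local injectivity of the geodesic ray
transform on surfaces, for tensors of any order and any smooth
attenuation, and the lens rigidity of convex surfaces that carry a
strictly convex function.
\end{abstract}
\maketitle

\section*{Introduction}
\noindent
Let $C$ be a compact convex subset of the plane and let
$f\in C_c^\infty(\R^2)$. Helgason's support theorem \cite{He} says that
\[
\int_\gamma f=0 \ \text{ for all lines $\gamma$ missing $C$}
\qquad\Longrightarrow\qquad \supp f\subseteq C.
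\]
There is also a local version. If $f$ is supported in a strictly convex
set, then its integrals over the lines close to a tangent line determine
$f$ near the point of tangency. Integration over geodesics is the
linearization of their length, and the corresponding nonlinear question
is the \emph{local boundary rigidity problem}: do the distances between
the boundary points near a point of strict convexity determine the metric
near that point? Stefanov, Uhlmann and Vasy \cite{SUV16,SUV21} proved
that they do in dimension at least three. We prove the same for surfaces.

\begin{Thm}\label{thm:rigid}
Let $g,g'$ be smooth metrics on a compact surface $M$, and let
$\partial M$ be strictly convex at $p$ for both of them. Suppose that
$d_g(x,y)=d_{g'}(x,y)$ for all $x,y\in\partial M$ near $p$. Then
$g=\psi^*g'$ near $p$, where $\psi$ is a diffeomorphism between
neighborhoods of $p$ in $M$ which is the identity on $\partial M$.
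\end{Thm}

We also solve the linear problem. The geodesic ray transform of a smooth
surface is locally injective at strictly convex boundary points. Up to the
natural gauge, this remains true for tensors and with a smooth attenuation
(Theorem \ref{thm:ray}). If the boundary is strictly convex and the
surface carries a strictly convex function, we obtain a support theorem,
global injectivity and lens rigidity (Corollary \ref{cor:ray} and Theorem
\ref{thm:lens}). Conjugate points are allowed.

Much is known on surfaces when the data are complete and there are no
conjugate points. On simple surfaces, the ray transform is injective by
Mukhometov \cite{Mu}. Attenuations and tensors are treated in \cite{SaU}
and \cite{PSU13}, and boundary rigidity is due to Pestov and Uhlmann
\cite{PU05}. See \cite{GMT} for nonconvex boundaries. With local data,
the results that we know for general surfaces assume real analyticity
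\cite{BQ,LSU,Kr,MST}. The local question for smooth surfaces is among
the open problems in \cite{PSU23}, and we are not aware of an earlier
solution.

Dimension two is special for the following reason. In higher dimensions,
every covector near $p$ is conormal to a short geodesic. This makes the
local problem elliptic, as Uhlmann and Vasy \cite{UV} showed. On a surface,
only the covectors close to the conormal of the boundary have this
property. Moreover, Boman \cite{Bo} found a smooth positive weight for which
the weighted Radon transform in the plane annihilates a nonzero compactly
supported function. A proof must therefore use a structure that geodesic
flows possess and general weights lack.

We use functions on the unit circle bundle which extend holomorphically
from each circle to the disc that it bounds. Our basic result, Theorem
\ref{thm:integral}, concerns a first integral of the geodesic flow which
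has this property outside a strictly convex set. It asserts that the
property continues across the boundary of the set. Convexity cannot be
dropped, even in the Euclidean plane.

\begin{Ex}
Let $h\in C^\infty(\R)$ vanish on $[-1,1]$ and be positive elsewhere. For
a point $z\in\C$ and a direction $\mu$ with $|\mu|=1$, put
$J(z,\mu)=h(\Im(z\bar\mu))$. Then $J$ is constant along lines and
vanishes for $|z|\le1$. For $|z|>1$ the function $J(z,\cdot)$ is real and
nonconstant, so it has no holomorphic extension to the disc.
\end{Ex}

The plan of the proof resembles that of \'Olafsson and Pasquale \cite{OP}.
They prove a support theorem for operators that degenerate on certain
walls. They touch the support from outside by a hyperplane, tilt the
hyperplane so that the contact point lies on no wall, and apply Holmgren's
theorem at that point. Our operator is the Cauchy--Riemann system of a
complex structure on the unit disc bundle, and the wall on which it
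degenerates is the unit circle bundle. We tilt a touching hypersurface so
that contact occurs off this wall. There Levi's extension theorem takes
the place of Holmgren's theorem. The two directions tangent to the convex
set need a separate argument, which is supplied by the edge-of-the-wedge
theorem of Ayrapetyan and Henkin.

Several other ingredients come from earlier work. The complex structure
is that of the transport twistor space of Bohr and Paternain \cite{BP}.
The first integrals of Subsection \ref{sub:first} are a version of the
local blow-down maps of Bohr, Monard and Paternain \cite{BMP1}. The
recovery of points as holomorphic discs goes back to LeBrun and Mason
\cite{LM}; see also \cite{BMP2}. Our propagation argument is modelled on
Kashiwara's watermelon theorem (see \cite[Section 9.6]{Ho}) and on the
theorem of Hanges and Tr\`eves \cite{HT}. Continuation of Hartogs type has
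recently replaced analyticity in another inverse problem with local data,
the Calder\'on problem \cite{OA}. We do not use the results of that paper.

Section \ref{sec:setting} fixes the notation and constructs holomorphic
first integrals. The uniqueness theorem is stated and proved in Section
\ref{sec:main}. It is applied to ray transforms in Section \ref{sec:ray}
and to rigidity in Section \ref{sec:rigid}, where Theorem \ref{thm:rigid}
is proved.

\section{Notation and setting}\label{sec:setting}

\subsection{Fourier modes and convexity}
All metrics are $C^\infty$. In this section and the next, $(M,g)$ is an
oriented surface without boundary. We write $SU$ for the unit circle
bundle over $U\subseteq M$, $\varphi_t$ for the geodesic flow, and $X$ for
its generator. A \emph{first integral} is a solution of $XJ=0$. Let $\D$
be the open unit disc, and let $B_R=\{z\in\C:|z|<R\}$.

In an oriented isothermal coordinate $z=x_1+ix_2$ we have
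$g=e^{2\sigma}|dz|^2$. A unit vector $v$ has coordinates $(z,\mu)$, where
$dz(v)=e^{-\sigma}\mu$ and $\mu=e^{i\theta}$. Then
\[
X=e^{-\sigma}\big(\cos\theta\,\partial_{x_1}+\sin\theta\,\partial_{x_2}
+(\sigma_{x_2}\cos\theta-\sigma_{x_1}\sin\theta)\,\partial_\theta\big).
\]
For a function $h$ of $z$ and $k\in\Z$ this gives
\begin{equation}\label{eq:X}
X(h\mu^k)=e^{-\sigma}(h_z-k\sigma_zh)\,\mu^{k+1}
+e^{-\sigma}(h_{\bar z}+k\sigma_{\bar z}h)\,\mu^{k-1}.
\end{equation}
We expand $u\in C^\infty(SU)$ as $u=\sum_k u_k(z)\mu^k$ and set
\[
\cH_m(U)=\{u\in C^\infty(SU): u_k=0\text{ for all }k<m\}.
\]
These spaces do not depend on the oriented isothermal coordinate. They
satisfy $\cH_m\cH_n\subseteq\cH_{m+n}$ and $X\cH_m\subseteq\cH_{m-1}$.
An element of $\cH_0(U)$ extends to a smooth function on
$U\times\overline\D$ which is holomorphic in $\mu$. We say that $u$ has
\emph{degree at most $m$} if $u_k=0$ for $|k|>m$. The words \emph{even}
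and \emph{odd} refer to the map $v\mapsto-v$.

\begin{Def}
A closed set $C\subseteq M$ is \emph{strictly convex at $p$} if
$C=\{\rho\ge0\}$ near $p$, where $\rho$ is smooth, $\rho(p)=0$,
$d\rho(p)\ne0$, and the Hessian of $\rho$ is negative definite at $p$.
A smooth function is \emph{strictly convex} if its Hessian is positive
definite.
\end{Def}

The first condition just means that $\partial C$ has positive geodesic
curvature at $p$. To see this, replace a defining function $\rho$ by
$\rho-\Lambda\rho^2$ with $\Lambda$ large.

\begin{Lemma}\label{lem:exit}
Let $C$ be strictly convex at $p$. For every small $t>0$ there is a
neighborhood $U$ of $p$ such that, for each $v\in SU$, at least one of the
vectors $\varphi_{\pm t}v$ is based outside $C$. In particular, if a
bounded first integral near $S_pM$ vanishes over the complement of $C$,
then it vanishes near $S_pM$.
\end{Lemma}
\begin{proof}
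The function $\rho$ is strictly concave along short geodesics through $p$
and vanishes at $p$. So it is negative at one of the times $\pm t$. By
compactness of $S_pM$, this persists for nearby vectors.
\end{proof}

\begin{Lemma}[Choice of the contact point]\label{lem:contact}
Let $K\subseteq M$ be compact, let $\lambda$ be strictly convex near $K$,
and let $p$ be a maximum point of $\lambda|_K$. Then, near $p$, the set $K$
is contained in a set which is strictly convex at $p$.
\end{Lemma}
\begin{proof}
If $d\lambda(p)\neq0$, take $\{\lambda\le\lambda(p)\}$. Otherwise $p$ is a
strict local minimum of $\lambda$, hence an isolated point of $K$. Then
take a small geodesic disc with $p$ on its boundary.
\end{proof}

\subsection{Holomorphic first integrals}\label{sub:first}
Fix a unit vector at $p$. Choose the coordinate so that this vector is
$(z,\mu)=(0,1)$ and $\sigma(0)=0$. Now replace $z$ by $z/\e$ and $g$ by
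$\e^{-2}g$. This multiplies $X$ by a constant and replaces $\sigma(z)$ by
$\sigma(\e z)$. We call the result an \emph{$\e$-chart} at $p$, and keep
the letters $z,\sigma,X$. Over $B_{10}$, the metric and its flow depend
smoothly on the small parameter $\e\ge0$, and they are Euclidean for $\e=0$.

Solutions as in the next lemma exist on all simple surfaces; see
\cite{SaU,BP}. We need a bound that is uniform in $\e$, so we include a
proof. It is based on the approximate inversion formula of \cite{PU04}.

\begin{Lemma}\label{lem:solve}
Let $m\in\Z$ and let $\e$ be small enough. For each
$h\in C^\infty(\overline B_2)$ there is $u\in\cH_{m+1}(B_1)$, with the
parity of $m+1$, such that
\[
Xu=h\mu^m,\qquad \|u\|_{C^1(B_1\times\overline\D)}\le\Lambda\|h\|_{C^3}.
\]
The constant $\Lambda$ does not depend on $\e$ or $h$.
\end{Lemma}
\begin{proof}
For $f$ with compact support in $B_2$ and $v\in SB_3$, put
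\[
u^f(v)=\frac12\int_0^6
\big[(f\mu^m)(\varphi_{-t}v)-(f\mu^m)(\varphi_tv)\big]\,dt.
\]
The vectors $\varphi_{\pm6}v$ are based outside $B_2$, so $Xu^f=f\mu^m$.
Since $\varphi_t(-v)=-\varphi_{-t}v$, the function $u^f$ has the parity
of $m+1$. Let $Rf=2\sum_{k>m}u^f_k\mu^k$. By \eqref{eq:X},
\[
X(Rf)=(Tf)\mu^m,\qquad
Tf=2e^{-\sigma}\big(\partial_{\bar z}+(m+1)\sigma_{\bar z}\big)u^f_{m+1}.
\]
The two terms of $u^f$ contribute equally to $u^f_{m+1}$. Hence
\[
2u^f_{m+1}(z)=-\frac1\pi\int_0^{2\pi}\!\!\int_0^6
(f\mu^m)\big(\varphi_t(z,e^{i\theta})\big)\,e^{-i(m+1)\theta}\,dt\,d\theta.
\]

Write the base point of $\varphi_t(z,e^{i\theta})$ as $z+se^{i\omega}$.
The map $(t,\theta)\mapsto(s,\omega)$ is smooth up to $t=0$, depends
smoothly on $(\e,z)$, and is the identity for $\e=0$. At $t=0$ we have
$s=0$, $\omega=\theta$ and $\partial_ts=e^{-\sigma(z)}$. We may therefore
use $(s,\omega)$ as variables of integration. The integrand becomes
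$f(z+se^{i\omega})$ times a smooth factor, and this factor equals
$e^{\sigma(z)-i\omega}$ whenever $s=0$ or $\e=0$. It follows that
\[
2u^f_{m+1}(z)=-\frac{e^{\sigma(z)}}\pi\int_\C\frac{f(z+y)}{y}\,dy
+\e\int_\C k_0(z,y)f(z+y)\,dy .
\]
Here $dy$ is Lebesgue measure, and $k_0$ is smooth as a function of
$(\e,z,|y|,\arg y)$.

The first term is $e^\sigma$ times the Cauchy transform of $f$, which
inverts $\partial_{\bar z}$. When differentiating the second term, we
integrate by parts in $y$ to remove the derivative from $f$. Since
$\sigma/\e$ is smooth, we find on $B_2$ that
\[
Tf=f+\e Kf,\qquad Kf(z)=\int_\C\frac{k_1(z,y)}{|y|}\,f(z+y)\,dy,
\]
with $k_1$ of the same type as $k_0$. Differentiation under the integral
sign shows that $K$ is bounded in the $C^3$ norm, uniformly in $\e$. The
form of the kernel also shows that $K$ is a pseudodifferential operator of
order $-1$.

Choose $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. For small $\e$, a
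Neumann series solves $f+\e\chi Kf=\chi h$ with $\supp f\subseteq\supp\chi$
and $\|f\|_{C^3}\le2\|\chi h\|_{C^3}$. The solution is smooth because $K$
has negative order. Take $u=Rf$. Summing its Fourier series bounds its
$C^1$ norm by a multiple of $\|u^f\|_{C^3}$, hence of $\|h\|_{C^3}$.
\end{proof}

\begin{Cor}\label{cor:first}
In an $\e$-chart with $\e$ small, there are odd first integrals on $SB_1$
of the form
\begin{equation}\label{eq:first}
\xi=\mu\,e^{-\sigma+a},\qquad \zeta=e^\sigma(z\mu^{-1}-\bar z\mu)+b,
\end{equation}
where $a\in\cH_2$ and $b\in\cH_1$ are $O(\e)$ in
$C^1(B_1\times\overline\D)$. Moreover $\xi^m\in\cH_m$ for every $m\in\Z$.
The first integral $w=\xi\zeta$ is even, belongs to $\cH_0$, and has
$w_0=z$.
\end{Cor}
\begin{proof}
By \eqref{eq:X},
\[
X(\mu e^{-\sigma})=-2e^{-\sigma}\sigma_z\mu\cdot\mu e^{-\sigma},\qquad
X\big(e^\sigma(z\mu^{-1}-\bar z\mu)\big)=2(z\sigma_z-\bar z\sigma_{\bar z}).
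\]
Use Lemma \ref{lem:solve} to solve $Xa=2e^{-\sigma}\sigma_z\mu$ and
$Xb=-2(z\sigma_z-\bar z\sigma_{\bar z})$. The remaining assertions can be
read off from \eqref{eq:first}.
\end{proof}

\subsection{The complex structure on the disc bundle}
On $B_1\times\overline\D$ consider the vector fields
\[
V=\mu\partial_\mu-\bar\mu\partial_{\bar\mu},\qquad
D=\partial_z-\sigma_zV,\qquad
\bar D=\partial_{\bar z}+\sigma_{\bar z}V,\qquad
\Xi=\bar D+\mu^2D,
\]
and put $\Delta=1-|\mu|^4$. The field $\Xi$ annihilates functions of
$|\mu|$, and it equals $\mu e^\sigma X$ on $|\mu|=1$. We have
$\Delta D=\bar\Xi-\bar\mu^2\Xi$ and $[D,\bar D]=2\sigma_{z\bar z}V$.
With $\kappa=\sigma_{\bar z}-\mu^2\sigma_z$, direct computation gives
\begin{align}
[\Xi,\partial_{\bar\mu}]&=\kappa\,\partial_{\bar\mu},\label{eq:b1}\\
[\partial_\mu,\Xi]&=\kappa\,\partial_\mu
+2\mu\Delta^{-1}(\bar\Xi-\bar\mu^2\Xi),\label{eq:b2}\\
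[\bar\Xi,\Xi]&=2\bar\mu^2\sigma_{\bar z}\,\Xi-2\mu^2\sigma_z\,\bar\Xi
+2\Delta\sigma_{z\bar z}V.\label{eq:b3}
\end{align}
For $|\mu|<1$, the fields $\Xi$, $\partial_{\bar\mu}$ and their conjugates
are linearly independent. By \eqref{eq:b1} and the Newlander--Nirenberg
theorem, $B_1\times\D$ is a complex surface whose $(0,1)$-vectors are
spanned by $\Xi$ and $\partial_{\bar\mu}$. Holomorphy of a function of
$(z,\mu)$ will always refer to this structure.

Comparison with \eqref{eq:X} shows that a series
$F=\sum_{k\ge0}F_k(z)\mu^k$ satisfies $\Xi F=0$ exactly when $X$
annihilates the same series on $|\mu|=1$. Hence the extension of a first
integral in $\cH_0(U)$ is holomorphic on $U\times\D$. Conversely, the
boundary value in $L^\infty(SU)$ of a bounded holomorphic function on
$U\times\D$ is a first integral in the sense of distributions.

\section{The uniqueness theorem}\label{sec:main}
\noindent
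All our applications follow from the next statement.

\begin{Thm}[Holmgren theorem for the geodesic flow]\label{thm:main}
Let $C$ be strictly convex at $p$, let $U$ be an open neighborhood of $p$,
and let $m\in\Z$. Suppose that $u\in C^\infty(SU)$ satisfies
\[
Xu\in\cH_{m-1}(U)\qquad\text{and}\qquad u\in\cH_m(U\setminus C).
\]
Then $u\in\cH_m(U')$ for some neighborhood $U'$ of $p$.
\end{Thm}

It is equivalent to its special case $m=0$, $Xu=0$.

\begin{Thm}\label{thm:integral}
Let $C$, $p$ and $U$ be as in Theorem \ref{thm:main}. If a smooth first
integral $J$ on $SU$ belongs to $\cH_0(U\setminus C)$, then it belongs to
$\cH_0(U')$ for some neighborhood $U'$ of $p$.
\end{Thm}

\begin{proof}[Proof that Theorem \ref{thm:integral} implies Theorem
\ref{thm:main}]
Work in an $\e$-chart at $p$, and let $u^-=\sum_{k<m}u_k\mu^k$. Then
$u^-=0$ outside $C$. The function $Xu^-$ lies in $\cH_{m-1}$ and has no
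modes above $m$, so $Xu^-=h_1\mu^{m-1}+h_2\mu^m$. Lemma \ref{lem:solve}
gives $u^+\in\cH_m(B_1)$ with $Xu^+=Xu^-$. Now $J=\xi^{-m}(u^--u^+)$ is a
first integral that belongs to $\cH_0$ outside $C$. By Theorem
\ref{thm:integral}, the function $u^-=u^++\xi^mJ$ belongs to $\cH_m$ near
$p$. Thus it vanishes there.
\end{proof}

For the rest of this section, let $J$ be as in Theorem \ref{thm:integral}.
Fix an $\e$-chart at $p$, with $\e$ small, in which the vectors $(0,\pm1)$
are tangent to $\partial C$ and $\partial_{x_2}$ points into $C$ at $p$.
Let $F$ be the holomorphic extension of $J$ to $(B_1\setminus C)\times\D$.

We want to continue $F$ to $U'\times\D$. The difficulty is that $U'$ must
not shrink as $|\mu|\to1$. We first continue $F$ near the two points
$(0,\pm1)$. This uses the fact that the tangent geodesic lies outside $C$
on both sides of $p$. We then touch the set to which $F$ does not extend by
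a strictly pseudoconvex hypersurface, and reach a contradiction. Two
classical extension theorems are needed.

\begin{Thm}[Edge-of-the-wedge theorem]\label{thm:AH}
Let $E\subset\C^2$ be a smooth totally real surface and let $e\in E$. Let
$N_+,N_-$ be smooth real three-dimensional submanifolds with boundary $E$
near $e$. Suppose that their inward directions $n_\pm\in\C^2/T_eE$ are
linearly independent over $\R$. Let $n\in\C^2$ be a vector whose class is
a combination of $n_+$ and $n_-$ with positive coefficients. Then each
continuous function on $N_+\cup N_-$ which is CR on $N_\pm\setminus E$
extends holomorphically to a wedge
\[
\{e'+y:\ e'\in E,\ |e'-e|<\delta,\ y\in\Gamma,\ |y|<\delta\},
\]
where $\delta>0$ and $\Gamma$ is an open cone containing $n$. The
extension is continuous up to $E$ and takes the given values there.
\end{Thm}

This is due to Ayrapetyan and Henkin \cite{AH}; see also Tumanov \cite{Tu}.

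\begin{Thm}[Levi's extension theorem]\label{thm:levi}
Let $\Psi$ be a smooth real function near a point $y_0$ of a complex
surface, with $d\Psi(y_0)\ne0$. Suppose that there is a $(1,0)$-vector $L$
at $y_0$ with
\begin{equation}\label{eq:levi}
L\Psi=0,\qquad \partial\bar\partial\Psi(L,\bar L)<0.
\end{equation}
Then a bounded holomorphic function on the side $\{\Psi<\Psi(y_0)\}$ near
$y_0$ extends holomorphically to a neighborhood of $y_0$, with the same
bound.
\end{Thm}

Indeed, the other side is strictly convex in suitable holomorphic
coordinates. The extension is given by Cauchy integrals in the complex
lines parallel to $L$, and the bound follows from the maximum principle.

For $\delta>0$ put
\[
Q=\{|x_1|<\delta,\ |x_2|<\delta\},\qquad
\D'=\{\mu\in\D:|1-\mu^2|<\delta\}.
\]

\begin{Prop}\label{prop:edge}
If $\delta$ is small enough, then $F$ extends to a bounded holomorphic
function on
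\[
\cW_0=\big((Q\setminus C)\times\D\big)\cup(Q\times\D').
\]
\end{Prop}
\begin{proof}
The function $v\mapsto J(-v)$ satisfies the same hypotheses as $J$, so it
suffices to work near $\mu=1$. Write $\mu=e^{-\tau+i\theta}$ with
$\tau\ge0$, and put $\beta=(\log\xi,\zeta)$. This map is holomorphic for
$\tau>0$, smooth up to $\tau=0$, and invariant under the flow on $\tau=0$.

For $t\in\{-\frac12,0,\frac12\}$ let $v_t=\varphi_t(0,1)=(t,1)+O(\e)$. By
\eqref{eq:first}, at $v_t$ we have
\begin{equation}\label{eq:dbeta}
\partial_{x_2}\beta=(0,2i),\qquad \partial_\theta\beta=(i,-2it),\qquad
\partial_\tau\beta=(-1,2t),
\end{equation}
up to errors $O(\e)$. Let $Y_t$ be a small neighborhood of $v_t$ in
$\{x_1=x_1(v_t),\ \tau\ge0\}$. By \eqref{eq:dbeta}, $\beta$ embeds $Y_t$
in $\C^2$. The three surfaces $\partial Y_t$ are transversal to the same
orbit of the flow. Hence their images have a common germ $E$ at
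$e=\beta(v_0)$, and $J$ defines a single function on $E$. By
\eqref{eq:dbeta} again, $T_eE$ is close to $i\R^2$, so $E$ is totally real.
The inward directions of $N_\pm=\beta(Y_{\pm1/2})$ are represented by
vectors close to $(-1,\pm1)$, while $n=\partial_\tau\beta(v_0)$ is close
to $(-1,0)$. So the geometric hypotheses of Theorem \ref{thm:AH} hold.

By strict convexity, the vectors $v_{\pm1/2}$ are based outside $C$. Thus
$F$ is defined on $Y_{\pm1/2}$, and $\beta$ transports it to a continuous
function on $N_+\cup N_-$. The hypersurfaces $N_\pm$ are foliated by the
holomorphic curves $\mu\mapsto\beta(z,\mu)$. The transported function is
holomorphic on these curves, so it is CR. Let $G$ be its extension to the
wedge.

For $(z,\mu)$ close to $(0,1)$ we have $\beta(z,e^{i\theta})\in E$ and
\[
\beta(z,\mu)=\beta(z,e^{i\theta})+\tau\big(n+o(1)\big).
\]
So $\beta(z,\mu)$ lies in the wedge when $\tau>0$. Therefore $G\circ\beta$
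is bounded and holomorphic near $(0,1)$, with continuous boundary value
$J$. For fixed $z\notin C$, the functions $G\circ\beta$ and $F$ are
holomorphic in $\mu$ and agree on an arc of the circle. Hence they coincide.
\end{proof}

Decreasing $\delta$, we may assume that $C\cap Q$ is the region on and
above a graph $x_2=h(x_1)$, where $h(0)=h'(0)=0$ and $|h|<\delta$. Choose
$\Lambda$ so large that
\[
r=x_2+\Lambda x_1^2>0\qquad\text{on }(C\cap Q)\setminus\{0\}.
\]
The level sets of $r$ in $Q\times\D$ contain whole discs and reach the wall
$|\mu|=1$. We tilt them by setting, for $\eta>0$,
\[
\Psi=r-\eta\Big(\log P+\frac{|\mu|^2}2\Big),\qquad
P=\frac{\Delta}{|1-\mu^2|^2}=\Re\frac{1+\mu^2}{1-\mu^2}.
\]

\begin{Lemma}\label{lem:barrier}
There is $\delta_1\in(0,\delta)$ such that, for all small $\eta>0$,
condition \eqref{eq:levi} can be satisfied at every point with
$|z|\le\delta_1$ and $\mu\in\D\setminus\D'$.
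\end{Lemma}
\begin{proof}
The estimates below are uniform on this set, and the constants do not
depend on $\delta_1$ or $\eta$. Put $\ell=\partial_\mu\log P$. Then
$|\ell|=2|\mu|/\Delta$, and $\partial_{\bar\mu}\ell=-|\ell|^2$ because $P$
is harmonic. Thus
\begin{equation}\label{eq:Psi}
\Psi_{\bar\mu}=-\eta\big(\bar\ell+\tfrac12\mu\big)=O(\eta/\Delta),\qquad
\Psi_{\mu\bar\mu}=\eta\big(|\ell|^2-\tfrac12\big).
\end{equation}
Since $\Xi$ annihilates functions of $|\mu|$, the function
\[
q=\Xi\Psi=\Xi r+\eta\,\Xi\log|1-\mu^2|^2
\]
has bounded first derivatives. It differs from
$\Xi x_2=\frac i2(1-\mu^2)$ by a term which is $O(\delta_1+\eta)$ together
with its $\mu$-derivative. So $q$ is bounded away from zero when
$\delta_1$ and $\eta$ are small, and
\begin{equation}\label{eq:q}
\frac{q_\mu}q-\frac{\Delta_\mu}\Delta=-\ell+O(\delta_1+\eta).
\end{equation}

For $(1,0)$-fields $L_1,L_2$ one has
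$\partial\bar\partial\Psi(L_1,\bar L_2)
=L_1\bar L_2\Psi-[L_1,\bar L_2]^{0,1}\Psi$.
From \eqref{eq:b2} and \eqref{eq:b3} we get
\begin{align*}
\partial\bar\partial\Psi(\partial_\mu,\partial_{\bar\mu})
&=\Psi_{\mu\bar\mu},\\
\partial\bar\partial\Psi(\partial_\mu,\Xi)
&=q_\mu-q\,\Delta_\mu/\Delta,\\
\partial\bar\partial\Psi(\bar\Xi,\Xi)
&=\bar\Xi q-2\bar\mu^2\sigma_{\bar z}\,q
+2\Delta\sigma_{z\bar z}\,\bar\mu\Psi_{\bar\mu}=O(1).
\end{align*}
Take $L=\partial_\mu-(\Psi_\mu/\bar q)\,\bar\Xi$. Then $L\Psi=0$. By
\eqref{eq:Psi} and \eqref{eq:q},
\begin{align*}
\partial\bar\partial\Psi(L,\bar L)
&=\Psi_{\mu\bar\mu}
-2\Re\Big[\Psi_{\bar\mu}\Big(\frac{q_\mu}q-\frac{\Delta_\mu}\Delta\Big)\Big]
+O(|\Psi_\mu|^2)\\
&=-\eta\big(|\ell|^2+\Re(\mu\ell)+\tfrac12\big)
+O\big(\eta(\delta_1+\eta)\Delta^{-2}\big).
\end{align*}
Finally, $|\ell|^2-|\ell|+\frac12\ge c\,(1+|\ell|^2)\ge c'\Delta^{-2}$ with
absolute constants $c,c'>0$. So the first term dominates when $\delta_1$
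and $\eta$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Call an open set $\cW$ with $\cW_0\subseteq\cW\subseteq Q\times\D$
\emph{admissible} if it has two properties: it is stable under decreasing
$x_2$ within $Q$, and $F$ has a holomorphic extension to $\cW$ that is
bounded by $\sup_{\cW_0}|F|$. The set $\cW_0$ is admissible. Every
component of the intersection of two admissible sets meets
$(Q\setminus C)\times\D$, so the two extensions agree on the intersection.
Hence there is a largest admissible set $\cW$. Its complement $\cZ$ in
$Q\times\D$ is relatively closed and lies in $C\times(\D\setminus\D')$.

Let $\cZ_1=\cZ\cap\{|z|\le\delta_1\}$, and let $c_1>0$ be the minimum of
$r$ on $C\cap\{|z|=\delta_1\}$. We claim that
\begin{equation}\label{eq:claim}
r\ge c_1\qquad\text{on }\cZ_1.
\end{equation}
We may assume that $\cZ_1\ne\emptyset$. On $\D\setminus\D'$ we have
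$P\le\delta^{-2}\Delta$, so $\Psi\to+\infty$ there as $|\mu|\to1$.
Therefore $\Psi$ attains its minimum over $\cZ_1$ at some point $y_0$.

Suppose that $|z(y_0)|<\delta_1$. Then, near $y_0$, the side
$\{\Psi<\Psi(y_0)\}$ lies in $\cW$. By Lemma \ref{lem:barrier} and Theorem
\ref{thm:levi}, $F$ extends from this side to a neighborhood $\mathcal N$
of $y_0$, with the same bound. Since $\partial_{x_2}\Psi=1$, we can take
$\mathcal N$ to be a coordinate box whose lower face in the $x_2$-direction
lies in this side. Each component of $\mathcal N\cap\cW$ then meets the
side, so the new extension agrees with the old one on $\mathcal N\cap\cW$.
Thus $\cW\cup\mathcal N$ is admissible. This is impossible because
$y_0\in\cZ$.

Hence $|z(y_0)|=\delta_1$, and
$\Psi\ge c_1-\eta(\log\delta^{-2}+\frac12)$ on $\cZ_1$. Letting $\eta\to0$
at a fixed point of $\cZ_1$ proves \eqref{eq:claim}.

By \eqref{eq:claim}, $F$ is bounded and holomorphic on $U_1\times\D$, where
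$U_1=\{|z|<\delta_1,\ r<c_1\}$ is a neighborhood of $p$. Its boundary value
$F^*$ is a bounded first integral on $SU_1$ without negative Fourier modes,
and $F^*=J$ outside $C$. By Lemma \ref{lem:exit}, $F^*=J$ almost everywhere
near $S_pM$. So $J$ has no negative modes near $p$.
\end{proof}

\section{Applications to ray transforms}\label{sec:ray}
\noindent
Now let $M$ be a surface with boundary. A \emph{chord} is a geodesic
$\gamma:[0,l]\to M$ with both ends on $\partial M$. For
$\alpha\in C^\infty(M)$ and $f\in C^\infty(SM)$, the attenuated ray
transform is
\[
I_\alpha f(\gamma)=\int_0^l f(\dot\gamma(t))
\exp\Big(\int_0^t\alpha(\gamma(s))\,ds\Big)\,dt .
\]
Functions of degree at most $m$ correspond to sums of symmetric tensor
fields of order at most $m$, and $X$ corresponds to the symmetrized
covariant derivative. If $u$ vanishes over $\partial M$, then
$I_\alpha((X+\alpha)u)=0$. We show that locally there is no other kernel.

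\begin{Thm}\label{thm:ray}
Let $\partial M$ be strictly convex at $p$, and let $f\in C^\infty(SM)$ have
degree at most $m$. Suppose that $I_\alpha f(\gamma)=0$ for all chords
contained in some neighborhood of $p$. Then $f=(X+\alpha)u$ near $p$, where
$u$ is smooth, has degree at most $m-1$, and vanishes over $\partial M$. In
particular, if $f$ is a function on $M$, then $f=0$ near $p$.
\end{Thm}
\begin{proof}
Extend $g$, $\alpha$ and $f$ across the boundary near $p$, choose an
orientation there, and write $M=\{\rho\ge0\}$. By Lemma \ref{lem:solve},
there is $h\in\cH_1$ near $p$ with $Xh=\alpha$. Cutting off and integrating
along geodesics, as in the proof of that lemma, gives a smooth solution of
$X\tilde u=e^hf$ near $S_pM$. By hypothesis, $\tilde u$ takes the same value
at the two ends of each short chord. For $v\in SM$ based near $p$ we may
therefore define $J(v)=\tilde u(\varphi_tv)$, where $t$ is small and
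$\varphi_tv$ is based on $\partial M$. Such a $t$ exists by Lemma
\ref{lem:exit}.

The first integral $J$ is smooth. Near a vector of $S_pM$ that is
transversal to $\partial M$, this follows from the implicit function
theorem. Near a vector tangent to $\partial M$, the Morse lemma with
parameters gives coordinates $(y,s)\in\R^2\times\R$ in which the orbits are
the lines $y=\text{const}$ and $\rho=\rho_0(y)-s^2$. By Whitney's theorem,
the part of $\tilde u$ that is even in $s$ has the form $H(y,s^2)$ with $H$
smooth. Then $J=H(y,\rho_0(y))$. So $u=e^{-h}(\tilde u-J)$ is smooth,
vanishes over $\partial M$, and solves $(X+\alpha)u=f$.

Let $u^-$ be the sum of the modes $k\le-m$ of $e^hu$. Since
$X(e^hu)=e^hf\in\cH_{-m}$, we have $Xu^-\in\cH_{-m}$. We claim that $u^-$
vanishes to infinite order over $\partial M$. Suppose that $u^-=\rho^jb$
with $j\ge1$ and $b$ smooth. Divide $Xu^-$ by $\rho^{j-1}$ and restrict to
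the boundary. This shows that $(X\rho)b$ has no modes below $-m$ there. As
$X\rho=c\mu+\bar c\mu^{-1}$ with $c\ne0$, we get $|b_k|=|b_{k-2}|$ on
$\partial M$ for all $k\le-m$. The coefficients $b_k$ tend to zero, so they
all vanish on $\partial M$. The claim follows by induction on $j$.

Extend $u^-$ by zero and apply Theorem \ref{thm:main} with the index $1-m$.
It gives $u^-=0$ near $p$. Thus $e^hu\in\cH_{1-m}$, and so
$u\in\cH_{1-m}$. The same argument for the equation
$(X+\bar\alpha)\bar u=\bar f$ gives $\bar u\in\cH_{1-m}$. Hence $u$ has
degree at most $m-1$. For $m=0$ this means that $u=0$.
\end{proof}

\begin{Cor}\label{cor:ray}
Let $M$ be a compact surface with strictly convex boundary, and let
$\lambda$ be a strictly convex function on $M$.
\begin{enumerate}
\item[(a)] Let $f\in C^\infty(M)$ and $c\in\R$. If $I_\alpha f$ vanishes on
all chords that miss $\{\lambda\le c\}$, then
$\supp f\subseteq\{\lambda\le c\}$.
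\item[(b)] If $f\in C^\infty(SM)$ has degree at most $m$ and
$I_\alpha f=0$, then $f=(X+\alpha)u$ for a smooth $u$ of degree at most
$m-1$ that vanishes over $\partial M$.
\end{enumerate}
\end{Cor}
\begin{proof}
Since $\lambda$ is bounded and strictly convex, every geodesic extends to a
chord.

(a) Let $p$ maximize $\lambda$ on $\supp f$, and suppose that
$\lambda(p)>c$. Theorem \ref{thm:ray} excludes $p\in\partial M$. Also
$d\lambda(p)\neq0$, since $\supp f$ has no isolated points. Let $\gamma$ be
a short chord of $\{\lambda\le\lambda(p)\}$ near $p$. On its prolongation
in either direction we have $\lambda>\lambda(p)$, and hence $f=0$. So
$I_\alpha f(\gamma)=0$. Theorem \ref{thm:ray}, applied to
$\{\lambda\le\lambda(p)\}$, now gives $p\notin\supp f$, a contradiction.

(b) Integration along chords gives a solution of $(X+\alpha)u=f$ that
vanishes over $\partial M$. It is smooth over the interior of $M$. Near
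$\partial M$ it coincides with the function in Theorem \ref{thm:ray}. Let
$K$ be the closure of the set of points at which $u_k\ne0$ for some $k$
with $|k|\ge m$. Then $K$ is a compact subset of the interior. If it is not
empty, choose $p\in K$ as in Lemma \ref{lem:contact}. Solve $Xh=\alpha$ near
$p$ with $h\in\cH_1$. Theorem \ref{thm:main}, applied to $e^hu$, gives
$u\in\cH_{1-m}$ near $p$. The same holds for $\bar u$. This contradicts
$p\in K$.
\end{proof}

\section{Applications to boundary and lens rigidity}\label{sec:rigid}
\noindent
We now turn to the nonlinear problem. Theorem \ref{thm:main} applies to it
directly, because a conjugacy of geodesic flows carries first integrals to
first integrals. Primes denote objects attached to a second surface.

\begin{Thm}\label{thm:conj}
Let $(M,g)$ and $(M',g')$ be surfaces without boundary, and let
$C\subseteq M$ be strictly convex at $p$. Let $\Phi$ be a smooth map from a
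neighborhood of $S_pM$ to $SM'$ which carries $X$ to $X'$. Suppose that, over
the complement of $C$, the map $\Phi$ is the differential of a local
isometry. Then the same is true over a neighborhood of $p$.
\end{Thm}

For the proof we need to recognize the fibers of the circle bundle by means
of the first integrals of Corollary \ref{cor:first}. The symmetry
$v\mapsto-v$ enters here.

\begin{Lemma}\label{lem:disc}
In an $\e$-chart with $\e$ small, let $v:\partial\D\to SB_{1/4}$ be smooth.
Suppose that $\xi(v(\mu))/\mu$ and $w(v(\mu))$ extend to even holomorphic
functions on $\D$. Suppose also that the first has no zeros, and that the
second takes a value $z_1\in B_{1/4}$ at $0$. Then, after a rotation of the
parameter $\mu$,
\[
\xi(v(\mu))=\xi(z_1,\mu),\qquad \zeta(v(\mu))=\zeta(z_1,\mu).
\]
\end{Lemma}
\begin{proof}
We have $X\Re(z\bar\mu)=1+O(\e)$. So every orbit through $SB_{1/4}$ reaches,
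within $SB_1$, a vector $(ise^{i\theta},e^{i\theta})$ with $|s|\le\frac12$.
On these vectors \eqref{eq:first} gives
\[
(\log\xi,\zeta)=(i\theta,2is)+O(\e)\qquad
\text{in }C^1\big([-\tfrac12,\tfrac12]\times\R\big).
\]
Hence, if $(A,B)$ is the difference of any two values of $(\log\xi,\zeta)$
on $SB_{1/4}$, with any branches of the logarithm, then
\begin{equation}\label{eq:real}
|\Re A|+|\Re B|\le\Lambda\e\,(|A|+|B|),
\end{equation}
where $\Lambda$ is independent of $\e$.

Write $\xi(v(\mu))=\mu e^{h(\mu)}$ with $h$ holomorphic, and rotate the
parameter so that $h(0)$ is real. Since $\Re h=O(\e)$ on the circle,
$h(0)=O(\e)$. Put
\[
A(\mu)=h(\mu)+\sigma(z_1)-a(z_1,\mu),\qquad
B(\mu)=\zeta(v(\mu))-\zeta(z_1,\mu).
\]
These functions satisfy \eqref{eq:real} on $\partial\D$. The function $A$
is holomorphic, and $A(0)$ is real. Since $\zeta=w/\xi$, we have
$B=c\mu^{-1}+B^+$, where
\[
c=z_1\big(e^{-h(0)}-e^{\sigma(z_1)}\big),\qquad |c|\le|A(0)|,
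\]
and $B^+$ is holomorphic and odd. In particular $B^+(0)=0$. In the
normalized $L^2$ norm of the circle, Parseval's identity gives
\[
|c|\le\|A\|\le\sqrt2\,\|\Re A\|,\qquad
\|B^+\|=\sqrt2\,\|\Re B^+\|\le\sqrt2\,\big(\|\Re B\|+|c|\big).
\]
With \eqref{eq:real} we obtain $\|A\|+\|B\|\le O(\e)(\|A\|+\|B\|)$. So
$A=B=0$ for small $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Shrink $M$ so that $M\setminus C$ is connected, and write $\Phi=d\psi_0$
over this set. By continuity, $\Phi$ maps $S_pM$ isometrically onto a fiber
$S_{p'}M'$. Orient neighborhoods of $p$ and $p'$ so that $\psi_0$ preserves
orientation. Take an $\e$-chart at $p'$, scaling both metrics by the same
constant, and let $\xi,w$ be its first integrals. Near $p$ use any oriented
isothermal coordinate, with $g=e^{2\sigma}|dz|^2$.

The functions $\hat\xi=\xi\circ\Phi$ and $\hat w=w\circ\Phi$ are first
integrals near $S_pM$. Outside $C$, the first is odd and in $\cH_1$, and the
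second is even and in $\cH_0$. By Lemma \ref{lem:exit} and Theorem
\ref{thm:main}, these properties hold over a neighborhood of $p$.

Put $\psi=\hat w_0$. The lowest modes of the equations $X\hat w=0$ and
$X\hat\xi=0$ show, by \eqref{eq:X}, that $\psi$ and $e^\sigma\hat\xi_1$ are
holomorphic functions of $z$. The lowest modes of $w$ and $\xi$ are $z'$
and $v\mapsto dz'(v)$. Hence, outside $C$, we have $\psi=\psi_0$ and
\begin{equation}\label{eq:dpsi}
e^\sigma\hat\xi_1=\partial_z\psi .
\end{equation}
By analytic continuation, \eqref{eq:dpsi} holds near $p$.

For $z$ near $p$, apply Lemma \ref{lem:disc} to the loop
$\mu\mapsto\Phi(z,\mu)$. Its remaining hypotheses are open conditions which
hold at $z=p$. Comparing the coefficients of $\mu$ gives
$|\hat\xi_1|=e^{-\sigma'\circ\psi}$. Together with \eqref{eq:dpsi}, this
yields
\[
e^{\sigma'\circ\psi}\,|\partial_z\psi|=e^\sigma .
\]
So $\psi$ is a local isometry. The maps $d\psi$ and $\Phi$ both intertwine
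the flows, and they agree outside $C$. By Lemma \ref{lem:exit} they agree
near $S_pM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
We begin with the standard reduction of \cite{Mi,LSU}. Use boundary normal
coordinates for each metric, with the same coordinate $x_1$ on
$\partial M$. Then $g=G\,dx_1^2+dx_2^2$ and $g'=G'dx_1^2+dx_2^2$ on
$\{x_2\ge0\}$. The distances determine the boundary metric, so $G=G'$ for
$x_2=0$.

Suppose that the Taylor series of $G$ and $G'$ differ somewhere on a small
boundary arc about $p$. Let $k$ be the lowest order at which this happens.
Then $G-G'=x_2^kh$, with, say, $h>0$ near some point of the arc. A short
minimizing $g$-chord near that point is strictly shorter for $g'$. This
contradicts the equality of distances. So the Taylor series agree, and both
metrics extend smoothly to $\{x_2<0\}$ with the same values there.

By strict convexity, two distinct boundary points $x,y$ near $p$ are joined
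by exactly one short chord for each metric. Its length is $d(x,y)$. The
tangential components of its initial and final velocities are given by
$-\partial_xd$ and $\partial_yd$. Thus the short chords of the two metrics
have the same lengths and the same initial and final vectors.

For a $g$-unit vector $v$ based near $p$, put
\begin{equation}\label{eq:Phi}
\Phi(v)=\varphi'_{-t}\,\varphi_tv,
\end{equation}
where $t$ is small and $\varphi_tv$ is based in $\{x_2<0\}$. Such a $t$
exists by Lemma \ref{lem:exit}, and the value does not depend on $t$ by the
preceding paragraph. So $\Phi$ is smooth, intertwines the flows, and is the
identity over $\{x_2<0\}$. Theorem \ref{thm:conj} gives an isometry $\psi$
near $p$ which is the identity on $\{x_2\le0\}$. Its restriction to $M$ is
the required map.
\end{proof}

We finish with the global problem. Let two compact surfaces have a common
boundary with the same induced metric. Identify their unit vectors at the
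boundary by their tangential and normal components. The surfaces have the
same \emph{lens data} if geodesics that enter with the same vector leave
after the same time and with the same vector.

\begin{Thm}\label{thm:lens}
Let $(M,g)$ and $(M',g')$ be compact connected surfaces with strictly convex
boundary and the same lens data. Suppose that $(M,g)$ carries a strictly
convex function. Then there is an isometry of $M$ onto $M'$ which is the
identity on the boundary.
\end{Thm}
\begin{proof}
The distance between two nearby boundary points is the least length of a
chord joining them, so it is the same in $M$ and $M'$. As in the preceding
proof, the metrics have the same Taylor series at the boundary in normal
coordinates. Hence we can attach the same thin collar $N$, foliated by
strictly convex curves, to both surfaces. This gives smooth open surfaces
$M_e$ and $M_e'$, in which a geodesic that leaves $M$ or $M'$ does not
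return.

Every maximal geodesic of $M_e$ meets $N$, because $M$ carries a strictly
convex function. Consider a geodesic of $M_e$ and one of $M_e'$ which share
a vector over $N$. By the equality of lens data, they lie in $N$ at the same
times and agree at those times. Therefore \eqref{eq:Phi}, with any $t$ for
which $\varphi_tv$ is based in $N$, defines a smooth injective map
$\Phi:SM_e\to SM_e'$. It intertwines the flows, is the identity over $N$,
and maps $SM$ into $SM'$.

Let $K\subseteq M$ be the compact set of points near which $\Phi$ is not the
differential of a local isometry. If $K\ne\emptyset$, Lemma
\ref{lem:contact} gives a point of $K$ at which Theorem \ref{thm:conj}
applies, a contradiction. Hence $\Phi=d\psi$ for a local isometry
$\psi:M_e\to M_e'$. It is injective because $\Phi$ is. The set
$\psi(M)=\psi(M_e)\cap M'$ is compact and open in $M'$, so it equals $M'$.
\end{proof}

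\begin{Ex}[The inverse kinematic problem]
Let $c>0$ be a smooth sound speed on the closed unit disc, not necessarily
radial. Suppose that it satisfies the Herglotz condition
$\partial_r(r/c)>0$, where $r=|x|>0$. Then the circles about the origin are
strictly convex for $g=c^{-2}|dx|^2$, and $e^{\Lambda r^2}$ is strictly
convex for large $\Lambda$. Let $c'$ be another smooth speed with the same
boundary values, strictly convex boundary and the same lens data. The
isometry of Theorem \ref{thm:lens} is a conformal map of the disc that fixes
the boundary. So it is the identity, and $c'=c$.
\end{Ex}

\begin{thebibliography}{99}

\bibitem{AH} R.~A. Ayrapetyan and G.~M. Henkin, Analytic continuation of
CR-functions through the ``edge of the wedge'', \emph{Dokl. Akad. Nauk SSSR}
259 (1981).

\bibitem{BMP1} J. Bohr, F. Monard and G.~P. Paternain, Local and global
blow-downs of transport twistor spaces, preprint, 2024.

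\bibitem{BMP2} J. Bohr, F. Monard and G.~P. Paternain, Biholomorphism
rigidity for transport twistor spaces, preprint, 2024.

\bibitem{BP} J. Bohr and G.~P. Paternain, The transport Oka--Grauert
principle for simple surfaces, \emph{J. \'Ec. polytech. Math.} 10 (2023).

\bibitem{Bo} J. Boman, An example of non-uniqueness for a generalized Radon
transform, \emph{J. Anal. Math.} 61 (1993).

\bibitem{BQ} J. Boman and E.~T. Quinto, Support theorems for real-analytic
Radon transforms, \emph{Duke Math. J.} 55 (1987).

\bibitem{GMT} C. Guillarmou, M. Mazzucchelli and L. Tzou, Boundary and lens
rigidity for non-convex manifolds, \emph{Amer. J. Math.} 143 (2021).

\bibitem{HT} N. Hanges and F. Tr\`eves, Propagation of holomorphic
extendability of CR functions, \emph{Math. Ann.} 263 (1983).

\bibitem{He} S. Helgason, \emph{The Radon Transform}, 2nd ed.,
Birkh\"auser, 1999.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial
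Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{Kr} V.~P. Krishnan, A support theorem for the geodesic ray
transform on functions, \emph{J. Fourier Anal. Appl.} 15 (2009).

\bibitem{LSU} M. Lassas, V. Sharafutdinov and G. Uhlmann, Semiglobal
boundary rigidity for Riemannian metrics, \emph{Math. Ann.} 325 (2003).

\bibitem{LM} C. LeBrun and L.~J. Mason, Zoll manifolds and complex surfaces,
\emph{J. Differential Geom.} 61 (2002).

\bibitem{MST} M. Mazzucchelli, M. Salo and L. Tzou, A general support
theorem for analytic double fibration transforms, preprint, 2023.

\bibitem{Mi} R. Michel, Sur la rigidit\'e impos\'ee par la longueur des
g\'eod\'esiques, \emph{Invent. Math.} 65 (1981).

\bibitem{Mu} R.~G. Mukhometov, The reconstruction problem of a
two-dimensional Riemannian metric, and integral geometry,
\emph{Dokl. Akad. Nauk SSSR} 232 (1977).

\bibitem{OP} G. \'Olafsson and A. Pasquale, Support properties and
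Holmgren's uniqueness theorem for differential operators with hyperplane
singularities, arXiv:math/0410581.

\bibitem{OA} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem
from one boundary patch, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PSU13} G.~P. Paternain, M. Salo and G. Uhlmann, Tensor tomography
on surfaces, \emph{Invent. Math.} 193 (2013).

\bibitem{PSU23} G.~P. Paternain, M. Salo and G. Uhlmann, \emph{Geometric
Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University
Press, 2023.

\bibitem{PU04} L. Pestov and G. Uhlmann, On characterization of the range
and inversion formulas for the geodesic X-ray transform,
\emph{Int. Math. Res. Not.} (2004).

\bibitem{PU05} L. Pestov and G. Uhlmann, Two dimensional compact simple
Riemannian manifolds are boundary distance rigid, \emph{Ann. of Math.} 161
(2005).

\bibitem{SaU} M. Salo and G. Uhlmann, The attenuated ray transform on simple
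surfaces, \emph{J. Differential Geom.} 88 (2011).

\bibitem{SUV16} P. Stefanov, G. Uhlmann and A. Vasy, Boundary rigidity with
partial data, \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{SUV21} P. Stefanov, G. Uhlmann and A. Vasy, Local and global
boundary rigidity and the geodesic X-ray transform in the normal gauge,
\emph{Ann. of Math.} 194 (2021).

\bibitem{Tu} A. Tumanov, Extending CR functions from manifolds with
boundaries, \emph{Math. Res. Lett.} 2 (1995).

\bibitem{UV} G. Uhlmann and A. Vasy, The inverse problem for the local
geodesic ray transform, \emph{Invent. Math.} 205 (2016).

\end{thebibliography}

\end{document}
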